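\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\wt}{\widetilde}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Combinatorial negative curvature and dimension]{Combinatorial negative curvature and the dimension of a triangulated manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimensions in which Gromov hyperbolicity of a closed aspherical manifold can always be certified by a triangulation whose short loops have small filling diagrams. In dimensions above four, a single condition of this kind is necessary and sufficient. In dimensions three and four no such condition exists. In dimension three, each such condition is met by only finitely many hyperbolic manifolds of bounded volume. In particular, the converse to Thurston's conjecture on $5/6^*$--triangulations is false.
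\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

Let $\rho\ge 1$. Call a simplicial complex \emph{$\rho$--filled} if every homotopically trivial loop of length $\ell\le 44^3\rho$ has a filling diagram with at most $\rho\ell$ triangles. By Gromov's local-to-global principle, a finite $\rho$--filled complex has hyperbolic fundamental group. For a suitable $\rho$, this condition is implied by several sharper notions of combinatorial negative curvature. One is Thurston's $5/6^*$--condition on a triangulated $3$--manifold: all edges have degree $5$ or $6$, and no triangle has two edges of degree $5$. Thurston's conjecture that it forces hyperbolicity was proved by Elder, McCammond and Meier \cite{EMM}. Another is the more general \emph{$8$--location} of Osajda \cite{Osa}, together with its variant studied by Laz\u{a}r \cite{Laz}.

Osajda proposed small fillings of short loops as the general scheme behind such criteria. He asked for analogues of Thurston's condition for manifolds of dimension four and higher \cite[Section 5]{Osa}. His own criterion includes local $5$--largeness, which no triangulated manifold of dimension above four satisfies \cite{PS}.
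\medskip

This paper concerns the converse problem. Is there one condition in this scheme that is satisfied by some triangulation of \emph{every} aspherical manifold with hyperbolic fundamental group? In high dimensions there is, and it does not even depend on the dimension.

\begin{theoremA}
There is a universal constant $\rho_0$ with the following property. A closed aspherical PL manifold of dimension at least $5$ has Gromov hyperbolic fundamental group if and only if it has a $\rho_0$--filled flag triangulation.
\end{theoremA}

No finite covers are taken, and neither residual finiteness nor a metric of negative curvature is assumed. The bound on the dimension is sharp.

\begin{theoremB}
Let $\rho\ge 1$.
\begin{enumerate}
\item For every $V$, only finitely many closed hyperbolic $3$--manifolds of volume at most $V$ have a $\rho$--filled triangulation.
\item There is a closed aspherical PL $4$--manifold with Gromov hyperbolic fundamental group that has no $\rho$--filled triangulation.
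\end{enumerate}
\end{theoremB}

It follows that all but finitely many Dehn surgeries on a hyperbolic knot have no $5/6^*$--triangulation, and no $8$--located locally $5$--large triangulation. The closest earlier result known to us is due to Li \cite{Li}. He showed that only finitely many Dehn fillings of a knot manifold without closed essential surfaces have nonpositively curved cubings.

The source of Theorem B is a combinatorial Margulis lemma. It requires no bound on the degrees of vertices or edges, and it is false in dimensions above four.

\begin{theoremC}
For every $\rho\ge1$ there is $\varepsilon>0$ with the following property. If $X$ is a $\rho$--filled triangulation of a closed aspherical manifold of dimension at most $4$, then every nontrivial element of $\pi_1(X)$ has stable translation length at least $\varepsilon$ on the $1$--skeleton of $\wt X$.
\end{theoremC}

Theorem A is proved in Section~\ref{s:high}. We tile the universal cover, and move handles from tile to tile until the nerve of the tiling is essentially a Rips complex. This is in the spirit of Walkup's neighborly triangulations \cite{Walk} and of the constructions of $UV^1$--maps in \cite{BFM}. Theorems B and C are proved in Section~\ref{s:low}. The main tool there is van Kampen's embedding obstruction, whose use for group actions goes back to \cite{BKK}. Section~\ref{s:fin} contains applications, and lists the questions on $8$--location itself that we do not settle.

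\section{Preliminaries}
\label{s:prel}

\subsection{Complexes and area}
\label{s:area}

A \emph{complex} is a cell complex made of simplices glued along faces by affine isomorphisms. It need not be simplicial. Paths and loops are edge paths, $|\gamma|$ is the length of $\gamma$, and $d$ is the path metric on the $1$--skeleton. The \emph{area} of a homotopically trivial loop is the least number of triangles in a filling (van Kampen) diagram for it. The \emph{isoperimetric constant} of a complex $X$ is
\[
K(X)=\sup \operatorname{Area}(\gamma)/|\gamma|,
\]
where $\gamma$ runs over the homotopically trivial loops. Clearly $K(X)=K(\wt X)$. The following facts are standard; see \cite[III.H.2]{BH}.

\begin{lemma}
\label{l:std}
Let $X$ be a simply connected complex.
\begin{enumerate}
\item If $K(X)\le K$, then $X^{(1)}$ is $\delta$--hyperbolic with $\delta$ depending only on $K$.
\item If $X^{(1)}$ is $\delta$--hyperbolic and every loop $\gamma$ has area at most $f(|\gamma|)$, then $K(X)$ is bounded in terms of $\delta$ and the function $f$.
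\end{enumerate}
\end{lemma}

The next two lemmas compare isoperimetric constants. It is important that their bounds do not involve the dimension.

\begin{lemma}[Stars]
\label{l:stars}
Let $N$ be a simply connected complex and let $Y$ be a connected complex. Suppose that we are given distinct vertices $c_v$ of $Y$, called \emph{centers}, indexed by the vertices $v$ of $N$. Suppose that for every edge of $N$, with ends $v,w$, we are given a \emph{standard} path of length two from $c_v$ to $c_w$. Assume that:
\begin{enumerate}
\item[(a)] no edge of $Y$ has both ends at centers, and every edge with no end at a center is opposite to a center in some triangle;
\item[(b)] every path of length two between centers is homotopic, across at most two triangles, to a standard or constant path;
\item[(c)] the standard paths along the boundary of any triangle of $N$ form a loop of area at most $6$.
\end{enumerate}
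Then $Y$ is simply connected and $K(Y)\le 6K(N)+3$.
\end{lemma}
\begin{proof}
Take a loop of length $\ell$. By (a), at the cost of $\ell$ triangles it becomes a concatenation of at most $\ell$ paths of length two between centers. By (b), at the cost of $2\ell$ more triangles these paths become standard. The result corresponds to a loop of length at most $\ell$ in $N$. By (c), its area is at most $6K(N)\ell$.
\end{proof}

\begin{lemma}
\label{l:bary}
The barycentric subdivision $Y'$ of a complex $Y$ satisfies $K(Y')\le 6K(Y)+3$.
\end{lemma}
\begin{proof}
For each cell $\tau$ choose a corner, and let $a_\tau$ be the path of length at most one from the barycenter of $\tau$ to this corner. An edge $e$ of $Y'$ joins the barycenter of a cell $\tau$ to the barycenter of a face $\sigma$ of $\tau$. The subdivided simplex $\tau$ is a cone on its boundary. Hence $a_\tau^{-1}ea_\sigma$ is homotopic, across at most three triangles, to a subdivided edge of $Y$ or to a constant path. So a loop of length $\ell$ in $Y'$ is homotopic, across at most $3\ell$ triangles, to a subdivided loop of $Y$ of length at most $\ell$. Finally, each triangle of $Y$ consists of six triangles of $Y'$.
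\end{proof}

\subsection{Filling and location}
\label{s:fill}

We use Gromov's local-to-global principle in the form proved by Babson, Hoffman and Kahle \cite[Theorem 3.11]{BHK}. Let $X$ be a finite simplicial complex and let $\rho\ge 1$. If every loop $\gamma$ of area at most $44^3\rho^2$ has area at most $\rho|\gamma|$, then $K(X)\le 44\rho$. For loops longer than $44^3\rho$ the hypothesis is automatic. Thus, for finite simplicial complexes,
\begin{equation}
\label{e:logl}
K(X)\le \rho\quad\Longrightarrow\quad X \text{ is $\rho$--filled}\quad\Longrightarrow\quad K(X)\le 44\rho .
\end{equation}
From now on we may therefore work with $K(X)$.

\begin{prop}
\label{p:loc}
There is a universal $\rho$ such that every $8$--located locally $5$--large complex is $\rho$--filled. In particular, so is every $5/6^*$--triangulation of a $3$--manifold.
\end{prop}
\begin{proof}
By \cite[Theorems 3.3 and 3.4]{Osa}, the universal cover is $\delta$--hyperbolic for a universal $\delta$, and it has the property $SD'$. This property says the following about the balls $B_i$ and spheres $S_i$ around any vertex. Each edge of $S_{i+1}$ spans a triangle with a vertex of $B_i$. Any two neighbors in $B_i$ of a vertex $v\in S_{i+1}$ are joined by a path of length at most two in the intersection of $B_i$ with the link of $v$. Hence a loop of length $\ell$ in $B_{i+1}$ can be pushed, across at most $3\ell$ triangles, to a loop of length at most $2\ell$ in $B_i$. So the area of a loop is bounded by a universal function of its length, and Lemma~\ref{l:std}(2) applies. The last assertion follows from \cite[Theorem B]{Osa}.
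\end{proof}

The same argument applies to the second version of $8$--location, by the results of \cite{Laz}.

\subsection{Hyperbolic graphs}
\label{s:graphs}

We use the four point definition of $\delta$--hyperbolicity, with $\delta$ an integer. It implies that, if $m$ lies on a geodesic from $x$ to $z$, then for every $y$
\begin{equation}
\label{e:mid}
d(y,m)\le\max\{d(y,x)-d(x,m),\ d(y,z)-d(z,m)\}+2\delta .
\end{equation}
For an integer $R$, let $P_R$ be the $2$--skeleton of the Rips complex of the graph. Its simplices are the sets of at most three vertices of diameter at most $R$.

\begin{lemma}
\label{l:rips}
There is a universal $K_1$ such that, for every $\delta$--hyperbolic graph and every $R\ge 4\delta+2$, the complex $P_R$ is simply connected and $K(P_R)\le K_1$.
\end{lemma}
\begin{proof}
The path metric of $P_R$ is $\lceil d/R\rceil$, which is $2$--hyperbolic. Take a loop of length $\ell$ in $P_R$, and fix a vertex $o$ on it. Let $x$ be a vertex of the loop farthest from $o$. If $d(o,x)>R$, move $x$ by $\lfloor R/2\rfloor$ along a geodesic towards $o$. By \eqref{e:mid}, this is a homotopy across at most two triangles. Each vertex is moved at most $2\ell$ times, and then the loop can be coned off from $o$. So its area is at most $4\ell^2+\ell$, and Lemma~\ref{l:std}(2) applies.
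\end{proof}

The \emph{stable translation length} of an isometry $g$ is $\tau(g)=\lim_k d(x,g^kx)/k$. It satisfies $\tau(g^k)=|k|\tau(g)$ and $\tau(g)\le d(x,gx)$.

\begin{lemma}
\label{l:axis}
Let a group act geometrically on a $\delta$--hyperbolic graph, and let $g$ be an element of infinite order. There is a vertex $x$ such that $d(x,g^jx)\le |j|\tau(g)+L_0$ for all $j$, where $L_0$ depends only on $\delta$.
\end{lemma}
\begin{proof}
Let $c$ be a geodesic line joining the two fixed points of $g$ at infinity, and let $h=g^j$. The lines $c$ and $hc$ have the same ends. So there is $t$ with $d(hc(s),c(s+t))\le C$ for all $s$, where $C$ depends only on $\delta$. Iterating gives $\tau(h)\ge |t|-C$. Hence $d(c(0),hc(0))\le \tau(h)+2C$.
\end{proof}

Finally, we recall the Bestvina--Paulin construction; see \cite[Section 3]{Bes}. Fix a nonprincipal ultrafilter $\omega$.

\begin{lemma}[Limit tree]
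\label{l:tree}
Let a group $H$, generated by a finite set $S$, act on $\delta$--hyperbolic graphs $X_i$. Suppose that $\lambda_i=\min_{x}\max_{s\in S}d(x,sx)$ tends to infinity. Then $H$ acts without a global fixed point on an $\R$--tree, the $\omega$--limit of the rescaled graphs $X_i/\lambda_i$. Moreover, if a subgroup $A$ fixes an arc of this tree pointwise, then there are vertices $m_i\in X_i$ with the following property. For all $u,v\in A$ we have $d(m_i,[u,v]m_i)\le C$ for $\omega$--almost all $i$, where $C$ depends only on $\delta$.
\end{lemma}

Here $m_i$ is the midpoint of a segment approximating the arc. On the middle part of that segment, $u$ and $v$ act as translations up to an error depending only on $\delta$. No properness of the actions is needed.

\section{Dimensions above four}
\label{s:high}

In this section we prove Theorem A. Throughout, $M$ is a closed aspherical PL manifold of dimension $n\ge5$, and $\Gamma=\pi_1(M)$. The group $\Gamma$ is infinite and torsion-free. So it acts freely on the nonempty compact subsets of $\wt M$, and we make all choices equivariantly by making them on representatives of orbits. For PL topology we refer to \cite{RS}.

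\subsection{Tilings}
\label{s:til}

\begin{definition}[Tiling]
A \emph{tiling} is a locally finite $\Gamma$--invariant cover of $\wt M$ by compact connected PL $n$--submanifolds $C_v$, the \emph{tiles}, with the following local form. Near a point lying in exactly $k+1$ tiles, the cover is the product of $\R^{n-k}$ with the decomposition of a $k$--simplex, near its barycenter, into the dual cells of its vertices.

A \emph{face} is a component of the intersection of two tiles. A \emph{ridge} is a component of the intersection of three tiles. The \emph{nerve} is the $2$--complex with one vertex for each tile, one edge for each face, and one triangle for each ridge.
\end{definition}

Faces and ridges are compact manifolds of dimensions $n-1$ and $n-2$. The nerve may have multiple edges, but the vertices of each of its cells are distinct.

The dual cells of the vertices of an invariant triangulation form a tiling, whose nerve is the $2$--skeleton. More generally, color the vertices equivariantly so that each color spans a finite connected subcomplex. The unions of the dual cells of each color then form a tiling. Two edges with the same pair of colors belong to the same face whenever they lie in a common simplex. Every triangle with three colors gives a ridge.

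\subsection{From tilings to triangulations}
\label{s:tri}

\begin{lemma}
\label{l:balls}
Suppose that a tiling has simply connected tiles and a simply connected nerve $N$. Then there is a tiling by PL balls whose nerve $N'$ is simply connected and satisfies $K(N')\le 6K(N)+3$.
\end{lemma}
\begin{proof}
By Wall's theorem \cite[Theorem 3]{Wall}, a compact simply connected PL manifold of dimension $n\ge5$ has a handle decomposition with one $0$--handle and no $1$--handles. Dually, $C_v$ is built from a collar of $\partial C_v$ by adding handles of index at most $n-2$ and a single $n$--handle. Collapse the handles of index at most $n-2$ to their cores. We get a polyhedron $Q_v\subset C_v$ of dimension at most $n-2$ with the following property. The closed complement in $C_v$ of a regular neighborhood of
\[
Z_v=\partial C_v\cup Q_v
\]
is a ball.

Choose an invariant triangulation of $\wt M$ in which all tiles and all $Q_v$ are subcomplexes, and let $Y$ be its barycentric subdivision. For every face $F$ choose a spanning tree $T_F$ in the dual graph of the triangulated manifold $F$. We regard $T_F$ as a full subcomplex of $Y$. Its vertices are the barycenters of all $(n-1)$--simplices of $F$ and of some interior $(n-2)$--simplices. Color the vertices of $Y$ as follows:
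\begin{itemize}
\item the vertices in $C_v\setminus Z_v$ get the color $v$;
\item the vertices of $T_F$ get the color $F$;
\item every remaining vertex gets a color of its own.
\end{itemize}
The tile of color $v$ is a ball by the choice of $Q_v$. The other tiles are regular neighborhoods of trees or of points, so they are balls too. Let $N'$ be the nerve of this tiling. We make two observations.

First, every edge of $Y$ in $Z_v$ spans a triangle with a vertex of color $v$, namely the barycenter of an $n$--simplex of $C_v$.

Second, every color $\alpha\neq v$ occurring in $C_v$ is joined to $v$ by exactly one edge of $N'$. Indeed, let $z$ be a vertex of $Z_v$. Its link in $C_v$ is a ball or a sphere. This link meets $Z_v$ in the union of its boundary and a subcomplex of codimension at least two. The complement is therefore connected. Since $Z_v$ is full in $Y$, the complement deformation retracts to the span of the vertices of color $v$ in the link. So all edges from $z$ to the color $v$ belong to one face. By the first observation, adjacent vertices of color $\alpha$ give the same face. The color $\alpha$ spans a connected subcomplex, and the claim follows.

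Now apply Lemma~\ref{l:stars}, with the colors $v$ as centers and the paths $(v,F,w)$ as standard paths. Condition (a) is the first observation. For (b), consider a path $(v,\alpha,w)$. If $v=w$, it is a backtrack by the second observation. Otherwise $\alpha$ occurs in a face $F\subset C_v\cap C_w$. If $\alpha\ne F$, then $\alpha$ is the color of a single vertex of $F$, and this vertex is joined to $T_F$ by an edge in $F$. That edge spans triangles with both colors $v$ and $w$. So $(v,\alpha,w)$ is homotopic to $(v,F,w)$ across two triangles. For (c), apply this to the three faces containing a given ridge, with $\alpha$ the color of a vertex of the ridge.
\end{proof}

\begin{prop}
\label{p:tri}
Suppose that a tiling has simply connected tiles and a simply connected nerve $N$. Then $M$ has a flag PL triangulation $X$ with $K(X)\le 6^4(K(N)+1)$.
\end{prop}
\begin{proof}
Pass to the tiling by balls given by Lemma~\ref{l:balls}, with nerve $N'$. Choose an invariant triangulation in which its tiles are subcomplexes. For each face $F$, glue the $(n-1)$--simplices of $F$ abstractly along a spanning tree of the dual graph. This gives a ball without interior vertices, and $F$ is obtained from this ball by identifications on its boundary. Retriangulate the ball as the cone on its boundary, with apex $c_F$. Every other vertex of $F$ is now adjacent to $c_F$. Next, retriangulate every tile $C_v$ as the cone on its boundary, with apex $c_v$. We obtain an invariant complex $Y$, equivariantly PL homeomorphic to $\wt M$.

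Apply Lemma~\ref{l:stars} to $N'$ and $Y$, with standard paths $(c_v,c_F,c_w)$. Condition (a) is clear. A path $(c_v,y,c_v)$ is a backtrack. In a path $(c_v,y,c_w)$ with $v\neq w$, the vertex $y$ lies in a face $F\subset C_v\cap C_w$. If $y\ne c_F$, then an edge from $y$ to $c_F$ spans triangles with $c_v$ and with $c_w$. This gives (b), and (c) follows by taking $y$ in a ridge. Hence $K(Y)\le 6K(N')+3$.

The second barycentric subdivision $X$ of $Y/\Gamma$ is a flag simplicial complex. By Lemma~\ref{l:bary}, $K(X)$ is bounded by the fourth iterate of the map $K\mapsto 6K+3$, applied to $K(N)$.
\end{proof}

\subsection{Two moves}
\label{s:moves}

The next lemma lets us enlarge a nerve one orbit of cells at a time, without creating any other cells.

\begin{lemma}
\label{l:moves}
Let $N$ be the nerve of a tiling with simply connected tiles. Each of the following operations, performed together with its $\Gamma$--translates, turns $N$ into the nerve of another such tiling.
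\begin{description}
\item[(E) \rm(Edge move at $u$)] Given edges $ux$ and $uz$ with $x\ne z$, add a new edge $xz$ and a triangle bounded by these three edges.
\item[(T) \rm(Triangle move at $u$)] Given edges $ux,uy,uz$ and triangles $uxy,uyz,uzx$ containing them in pairs, add a triangle bounded by the three sides opposite to $u$.
\end{description}
\end{lemma}
\begin{proof}
(E) Let $F_x,F_z\subset \partial C_u$ be the two given faces. Choose a properly embedded arc in $C_u$ from an interior point of $F_x$ to an interior point of $F_z$. Take a thin neighborhood $[0,1]\times D^{n-1}$ of the arc, and transfer it from $C_u$ to $C_x$. This creates one new face, $\{1\}\times D^{n-1}\subset C_x\cap C_z$, and one new ridge, its boundary.

(T) Let $F_x,F_y,F_z\subset\partial C_u$ be the three given faces. They are connected. So there is a circle in $\partial C_u$ consisting of three arcs $A_x,A_y,A_z$, properly embedded in these faces, whose ends are interior points of the three given ridges. Since $C_u$ is simply connected and $n\ge5$, this circle bounds a properly embedded disc $D^2$ in $C_u$. The disc has codimension at least three, so it is locally flat. Take a thin neighborhood $D^2\times D^{n-2}$ that meets $F_x$ in $A_x\times D^{n-2}$, and similarly for $y$ and $z$. Cut $D^2$ by three radii into sectors over $A_x,A_y,A_z$. Transfer the three thickened sectors from $C_u$ to $C_x,C_y,C_z$, respectively. Each thickened radius is added to the face opposite to $u$ at the corresponding ridge. No new face appears. The only new ridge is $\{0\}\times D^{n-2}$, and it is adjacent to those three faces.

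In both cases, general position lets us assume that the translates of the chosen neighborhood are disjoint. So the move can be made equivariantly, and the result has the required local form. An old face or ridge changes only by losing neighborhoods of arcs or points of codimension at least two, and by gaining connected pieces attached to it. Thus none of them is split, and no two are merged. A tile changes only by losing a neighborhood of a disc of codimension at least three, and by gaining balls attached along discs in its boundary. So it remains simply connected.
\end{proof}

\subsection{Reaching the Rips complex}
\label{s:reach}

\begin{prop}
\label{p:nerve}
If $\Gamma$ is hyperbolic, then there is a tiling with simply connected tiles whose nerve $N$ is simply connected and satisfies $K(N)\le 2K_1+1$.
\end{prop}
\begin{proof}
Start with the tiling dual to the lift of any triangulation of $M$. Its nerve $N_0$ is a simply connected simplicial complex. Let $d$ be the path metric of $N_0$. It is $\delta$--hyperbolic for some $\delta$, and all distances below refer to $d$. For each pair of vertices $\{x,z\}$ at distance $r\ge2$, choose equivariantly a \emph{midpoint}. This is a vertex on a geodesic from $x$ to $z$, at distance at most $\lceil r/2\rceil$ from both. Put $r_0=4\delta+2$.

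We perform finitely many moves. Each pair of vertices will be joined by at most one \emph{main} edge, and possibly by some \emph{extra} edges. The edges of $N_0$ are main. A triangle is \emph{main} if its three sides are.
\medskip

\noindent
{\bf Step 1: short edges.} For $r=2,\ldots,r_0$ in turn, join each pair at distance $r$ by a main edge, using (E) at its midpoint. The result is a simply connected simplicial complex $Z$.
\medskip

\noindent
{\bf Step 2: small triangles.} There are finitely many orbits of triples of diameter at most $r_0$. Consider such a triple that does not yet span a triangle. The corresponding $3$--cycle has a filling diagram in $Z$ which is a nondegenerate simplicial map $p\mapsto\bar p$ from a triangulated disc $D$; see \cite[Lemma 1.6]{JS}. Choose a shelling of $D$. This is an ordering of its triangles such that each one after the first meets the union of the preceding ones in exactly one edge or exactly two edges. Choose a vertex $s$ outside the image of $D$.

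We cone the diagram off from $s$. That is, for each vertex $p$ of $D$ we provide an edge $e_p$ from $s$ to $\bar p$. For each edge $pq$ of $D$ we provide a triangle with sides $e_p$, $e_q$ and the main edge $\bar p\bar q$.

To begin, let $pq$ be an edge of the first triangle. Choose a path in $Z$ that starts at $s$, does not return to $s$, and ends with the edge $\bar p\bar q$. Applying (E) at its successive interior vertices, we get $e_p$, $e_q$ and the triangle over $pq$. Now go through the shelling. If a triangle $pqt$ is attached along $pq$ only, then (E) at $\bar p$ gives $e_t$ and the triangle over $pt$. After that, (T) at $\bar p$ gives the triangle over $qt$. The first triangle is treated in the same way. If $pqt$ is attached along $pq$ and $pt$, then (T) at $\bar p$ gives the triangle over $qt$.

Once the cone is complete, (T) at $s$ gives a main triangle on our triple. All edges created in this step are declared extra.
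\medskip

For each of these finitely many diagrams, let $B$ be the set of vertices in the image of $D$ and on the chosen path. Choose a vertex $o\notin B$. Fix $R\ge r_0$ so that all the sets $B\cup\{o\}$ have diameter at most $R$.
\medskip

\noindent
{\bf Step 3: the Rips complex.} We claim that, for $r=r_0,\ldots,R$ in turn, all edges and triangles of $P_r$ can be obtained as main ones. The case $r=r_0$ is done. For $r>r_0$, first join each pair at distance $r$ by a main edge, using (E) at its midpoint and two main edges.

Then add the triangles of diameter $r$, by induction on their number of sides of length $r$. Let $xyz$ be such a triangle with $d(x,z)=r$, and let $m$ be the midpoint of $\{x,z\}$. The triangle $xmz$ was created together with the edge $xz$, so we may assume that $y\ne m$. By \eqref{e:mid},
\[
d(y,m)\le\lceil r/2\rceil+2\delta<r .
\]
So the triangles $xmy$ and $zmy$ have fewer sides of length $r$ than $xyz$, and they are already present. Now (T) at $m$ gives $xyz$.
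\medskip

\noindent
{\bf Step 4: extra edges.} Consider one of the cones of Step 2, with its vertices $s$ and $o$. We claim that each of its extra edges $e$, from $s$ to some $x\in B$, can be made a side of a triangle whose other sides are the main edges $so$ and $ox$.

We argue in the order of creation. The edge $e$ was created by (E) at a vertex $x'\in B$, from the main edge $x'x$ and an earlier edge $e'$ from $s$ to $x'$. So there is a triangle $sx'x$ containing $e'$ and $e$. There is a triangle $sx'o$ containing $e'$ and two main edges, by Step 3 if $e'$ is main and by induction otherwise. The main triangle $xx'o$ is present by Step 3. Now (T) at $x'$ proves the claim.
\medskip

The final nerve $N$ contains $P_R$ and has the same vertices. Each edge of $N$ outside $P_R$ bounds a triangle together with two edges of $P_R$. So a loop of length $\ell$ is homotopic, across at most $\ell$ triangles, to a loop of length at most $2\ell$ in $P_R$. Lemma~\ref{l:rips} completes the proof.
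\end{proof}

\noindent
\emph{Proof of Theorem A. }
Put $\rho_0=6^4(2K_1+2)$. If $\Gamma$ is hyperbolic, then Propositions~\ref{p:nerve} and~\ref{p:tri} give a flag triangulation $X$ of $M$ with $K(X)\le\rho_0$. It is $\rho_0$--filled. The converse follows from \eqref{e:logl} and Lemma~\ref{l:std}(1).
\hfill$\square$

\section{Dimensions three and four}
\label{s:low}

We first prove Theorem C, and then deduce the two parts of Theorem B from it.

\subsection{Translation lengths}
\label{s:marg}

We need the van Kampen--Flores theorem in the following form \cite{Vol}. \emph{For every continuous map from the $2$--skeleton of a $6$--simplex to a contractible $4$--manifold, there are two disjoint triangles whose images intersect.} Indeed, for a generic map, the total number of intersection points between disjoint triangles is a homotopy invariant modulo $2$, and it is odd for maps into a chart.

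\begin{lemma}
\label{l:vk}
Let $Y$ be a triangulated contractible manifold of dimension at most $4$, with $K(Y)\le K$. Let an infinite cyclic group $\la g\ra$ act freely and simplicially on $Y$. Suppose that $L\ge 1$, and that a vertex $x$ satisfies $d(x,g^jx)\le L$ for $0\le j<N$. Then $N\le 301c^2$, where $c=3L+9KL$.
\end{lemma}
\begin{proof}
For $0<a<N$, choose a path $p_a$ of length at most $L$ from $x$ to $g^ax$. For $a,b>0$ with $a+b<N$, choose a filling diagram $D_{a,b}$ of area at most $3KL$ for the loop formed by $p_a$, $g^ap_b$ and $p_{a+b}$. Its image is a subcomplex with at most $c$ vertices.

Map the $2$--skeleton of the simplex on $\{0,\ldots,N-1\}$ to $Y$ as follows. For $i<j<k$, send the vertex $i$ to $g^ix$, the edge $ij$ to $g^ip_{j-i}$, and the triangle $ijk$ to $g^iD_{j-i,k-j}$. Let $S(\sigma)$ be the vertex set of the image of a triangle $\sigma$. Then $|S(\sigma)|\le c$. Moreover, shifting $\sigma$ by $t$ replaces $S(\sigma)$ by $g^tS(\sigma)$.

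Choose seven numbers from $\{0,\ldots,N-1\}$, independently and uniformly at random. The probability that two of them coincide is at most $21/N$. There are $70$ pairs of disjoint triples of positions. Fix such a pair, and condition on the values of the first triple, which we may assume form a triangle $\sigma$. For the second triple $(i,j,k)$ there are fewer than $4N^2$ possible values of $(j-i,k-i)$. The action is free. So for each of these values, at most $c^2$ values of $i$ give a triangle $\sigma'$ with $S(\sigma')\cap S(\sigma)\neq\emptyset$. This event therefore has probability at most $4c^2/N$.

If $N>301c^2$, then $(21+280c^2)/N<1$. So there are seven distinct numbers such that disjoint triangles on them have disjoint images. This contradicts the van Kampen--Flores theorem for $Y\times\R^{4-\dim Y}$.
\end{proof}

\noindent
\emph{Proof of Theorem C. }
By \eqref{e:logl} and Lemma~\ref{l:std}, we have $K(\wt X)\le K=44\rho$, and $\wt X^{(1)}$ is $\delta$--hyperbolic with $\delta$ depending only on $\rho$. Let $L=L_0+1$, with $L_0$ as in Lemma~\ref{l:axis}. Let $N$ be an integer greater than $301(3L+9KL)^2$. A nontrivial element $g\in\pi_1(X)$ has infinite order. If $\tau(g)<1/N$, then Lemma~\ref{l:axis} gives a vertex $x$ with $d(x,g^jx)\le L$ for $0\le j<N$. This contradicts Lemma~\ref{l:vk}. So we may take $\varepsilon=1/N$.
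\hfill$\square$

\subsection{Four-manifolds}
\label{s:four}

The next lemma is an instance of the reflection trick of Davis; compare \cite{AOS}. Recall that a flag complex is \emph{$5$--large}, or \emph{flag-no-square}, if each of its $4$--cycles has a diagonal.

\begin{lemma}
\label{l:davis}
Let $G$ be a hyperbolic group with a finite $2$--dimensional classifying space. Then $G$ embeds in the fundamental group of a closed aspherical PL $4$--manifold, and this fundamental group may be taken to be hyperbolic.
\end{lemma}
\begin{proof}
Thicken the classifying space to a compact PL $4$--manifold $U$ with handles of index at most two. By \cite{PS}, $\partial U$ has a $5$--large triangulation $L$. Its preimage $\wt L$ in the universal cover of $U$ is locally finite and $5$--large. Let $W$ be the right-angled Coxeter group with nerve $\wt L$. By \cite[Section 11.1]{Dav}, the group $E=W\rtimes G$ has a finite index subgroup that contains $G$ and is the fundamental group of a closed aspherical PL $4$--manifold. It remains to check that $E$ is hyperbolic.

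The group $E$ acts cocompactly on the cubical Davis complex of $W$. The vertex stabilizers are the conjugates of $G$, and the edge stabilizers have order two. This complex is hyperbolic by Gromov's no-square criterion, and it satisfies a linear isoperimetric inequality. Each of its edges lies in finitely many squares. An embedded cycle of bounded length bounds a disc with a bounded number of squares, so only finitely many such cycles pass through a given edge. In other words, the $1$--skeleton is fine. Thus $E$ is hyperbolic relative to $G$ \cite{Bow}. Since $G$ is hyperbolic, so is $E$ \cite[Corollary 2.41]{Osi}.
\end{proof}

\noindent
\emph{Proof of Theorem B(2). }
Let $H$ be an infinite hyperbolic group with property (T) and a finite $2$--dimensional classifying space. Random groups at densities between $1/3$ and $1/2$ are examples \cite{Oll}. Let $h$ generate a maximal cyclic subgroup of $H$, and put
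\[
G_k=H*_{h=t^k}\la t\ra .
\]
This group is hyperbolic \cite{BF}, and it has a finite $2$--dimensional classifying space. Let $M_k$ be the $4$--manifold given by Lemma~\ref{l:davis} for $G_k$.

Suppose that infinitely many $M_k$ have $\rho$--filled triangulations $X_k$. The graphs $\wt X_k^{(1)}$ are uniformly hyperbolic, and $H$ acts on each of them. A group with property (T) has a fixed point on every $\R$--tree. So, by Lemma~\ref{l:tree}, the numbers $\lambda_k$ for a fixed generating set of $H$ are bounded. Hence the translation length of $h$ on $\wt X_k^{(1)}$ is bounded independently of $k$. But then $\tau(t)=\tau(h)/k$ tends to zero, contradicting Theorem C.
\hfill$\square$

\subsection{Three-manifolds}
\label{s:three}

Property (T) is not available here, so we must control arc stabilizers in the limit tree. The usual argument counts the elements of small displacement, which we cannot do without a bound on degrees. We use the following lemma instead. A sequence of homomorphisms is \emph{eventually faithful} if each nontrivial element lies in only finitely many of their kernels.

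\begin{lemma}
\label{l:sub}
Let $X_i$ be triangulated closed orientable $3$--manifolds with $K(X_i)\le K$. Let $\Lambda$ be a finitely presented group, and let $\psi_i\colon\Lambda\to\pi_1(X_i)$ be eventually faithful. Suppose that the generators of $\Lambda$ move some vertex of $\wt X_i$ by a distance bounded independently of $i$. Then $\Lambda$ embeds in the fundamental group of a compact orientable $3$--manifold.
\end{lemma}
\begin{proof}
Represent the generators by loops of bounded length at a vertex of $X_i$. Fill the relators by diagrams of bounded area. The union of all the images is a connected subcomplex $Y_i\subset X_i$ with a bounded number of simplices. The map $\psi_i$ factors through a homomorphism $\theta_i\colon\Lambda\to\pi_1(Y_i)$. Up to isomorphism, there are finitely many possibilities for $Y_i$ together with the chosen loops. So we may assume that $(Y_i,\theta_i)$ does not depend on $i$. Then $\theta_i$ is injective. Finally, $\pi_1(Y_i)$ is the fundamental group of a regular neighborhood of $Y_i$ in $X_i$.
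\end{proof}

We apply this to an amalgam of surface groups, of the kind considered by Kapovich and Kleiner \cite{KK}. Let $F$ be the free group on $a,b$, and let
\[
\Sigma=\la a,b,a',b'\mid [a,b]=[a',b']\ra,\qquad \alpha_1=a,\quad\alpha_2=b,\quad\alpha_3=ab .
\]
Let $\Lambda$ be obtained from $\Sigma$ by amalgamating, for $j=1,2,3$, a copy $\Sigma_j$ of $\Sigma$ along $\la\alpha_j\ra$. It has sixteen standard generators.

\begin{lemma}
\label{l:lambda}
\begin{enumerate}
\item Each finite subset of $\Lambda$ is mapped injectively by some homomorphism $\Lambda\to F$ that sends every standard generator to a conjugate of $a$ or $b$.
\item The group $\Lambda$ does not embed in the fundamental group of a compact orientable $3$--manifold.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Map $\Lambda$ to $\Sigma$ by the identity on $\Sigma$, and by conjugation with a power of $\alpha_j$ on $\Sigma_j$. Then map $\Sigma$ to $F$ by fixing $a,b$ and sending $a',b'$ to the conjugates of $a,b$ by a power of $[a,b]$. The amalgamated subgroups are maximal cyclic, and the three subgroups $\la\alpha_j\ra$ are pairwise nonconjugate. So Baumslag's big powers argument \cite{Bau} shows that, for suitable large powers, the composition is injective on a given finite set.

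(2) By \cite{BF}, $\Lambda$ is hyperbolic, and its vertex groups are quasiconvex because its edge groups are. It is torsion-free. It is one-ended, being an amalgam of one-ended groups along infinite subgroups. The limit sets $\partial\Sigma$ and $\partial\Sigma_j$ are circles in $\partial\Lambda$. Since $\Sigma\cap\Sigma_j=\la\alpha_j\ra$, the circle $\partial\Sigma_j$ meets $\partial\Sigma$ exactly in the two fixed points of $\alpha_j$. Since $\Sigma_j\cap\Sigma_k$ is trivial for $j\ne k$, the three circles $\partial\Sigma_j$ are disjoint.

Any two of the $\alpha_j$ form a basis of $F$, which is the group of a one-holed torus in the surface. Hence their axes cross, and their pairs of fixed points are linked in $\partial\Sigma$. So $\partial\Lambda$ contains a circle with three disjoint, pairwise linked chords. This is the graph $K_{3,3}$, and thus $\partial\Lambda$ is not planar.

Suppose that $\Lambda$ embeds in the group of a compact orientable $3$--manifold. By Scott's core theorem and geometrization (see \cite{AFW}), the torsion-free one-ended hyperbolic group $\Lambda$ is then isomorphic to a convex cocompact Kleinian group. So $\partial\Lambda$ embeds in the $2$--sphere, a contradiction.
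\end{proof}

\noindent
\emph{Proof of Theorem B(1). }
Suppose that infinitely many distinct closed hyperbolic $3$--manifolds $M_i$ of bounded volume have $\rho$--filled triangulations $X_i$. A closed hyperbolic $3$--manifold double covers only finitely many manifolds. So, passing to orientation covers, we may assume that the $M_i$ are orientable.

We apply the J{\o}rgensen--Thurston theorem \cite[Chapter 5]{Thu}. After passing to a subsequence, the $M_i$ are Dehn fillings of one noncompact hyperbolic manifold $M_\infty$ of finite volume, and they converge to it geometrically. Put $H=\pi_1(M_\infty)$. The quotient maps $\varphi_i\colon H\to\pi_1(M_i)$ are eventually faithful. Through them, $H$ acts on the uniformly hyperbolic graphs $\wt X_i^{(1)}$. Define $\lambda_i$ as in Lemma~\ref{l:tree}. Passing to a subsequence again, we have two cases.
\medskip

\noindent
{\bf Case I: the $\lambda_i$ are bounded.} Let $u,v$ generate a cusp subgroup $\Z^2<H$. Their images commute, so $\varphi_i(u)=g_i^{p_i}$ and $\varphi_i(v)=g_i^{q_i}$ for some $g_i\neq1$. The translation lengths of these images are bounded. By Theorem C, we have $\tau(g_i)\ge\varepsilon$. So $p_i$ and $q_i$ are bounded, and we may assume that they are constant, equal to $p$ and $q$. Both are nonzero by eventual faithfulness. But then every $\varphi_i$ kills the nontrivial element $u^qv^{-p}$, a contradiction.
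\medskip

\noindent
{\bf Case II: $\lambda_i\to\infty$.} By Lemma~\ref{l:tree}, $H$ acts on an $\R$--tree without a global fixed point. By Morgan and Shalen \cite{MS}, the group of a finite volume hyperbolic $3$--manifold has no such action with abelian arc stabilizers. So some arc has a nonabelian pointwise stabilizer $A$. Being a nonabelian torsion-free Kleinian group, $A$ contains a free group of rank two. Two noncommuting commutators in this free group generate a copy of $F$. So we may regard $F=\la a,b\ra$ as a subgroup of $A$ in which $a$ and $b$ are commutators of elements of $A$. Their conjugates in $F$ are then such commutators too.

Exhaust $\Lambda$ by finite sets $E_k$. Let $\chi_k\colon\Lambda\to F$ be given by Lemma~\ref{l:lambda}(1) for $E_k$. By Lemma~\ref{l:tree} and eventual faithfulness, there is an index $i=i(k)$ with two properties. First, $\varphi_i$ is injective on $\chi_k(E_k)$. Second, the images under $\varphi_i\chi_k$ of the sixteen generators move $m_i$ by at most $C$. Thus the homomorphisms $\varphi_{i(k)}\chi_k$ satisfy the assumptions of Lemma~\ref{l:sub}. This contradicts Lemma~\ref{l:lambda}(2).
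\hfill$\square$

\section{Applications and final remarks}
\label{s:fin}

\subsection{The converse to Thurston's conjecture}

\begin{corollary}
Let $M$ be an orientable hyperbolic $3$--manifold of finite volume with one cusp. All but finitely many Dehn fillings of $M$ have no $8$--located locally $5$--large triangulation. In particular, they have no $5/6^*$--triangulation.
\end{corollary}
\begin{proof}
All but finitely many fillings are hyperbolic. Their volumes are smaller than the volume of $M$ and converge to it \cite{Thu}. So each manifold arises from only finitely many slopes. Now apply Proposition~\ref{p:loc} and Theorem B(1).
\end{proof}

\subsection{Finite covers}

The obstruction in dimension three disappears in finite covers.

\begin{prop}
\label{p:virt}
There is a universal $\rho$ such that every closed hyperbolic $3$--manifold has a finite cover with a $\rho$--filled triangulation.
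\end{prop}
\begin{proof}
By residual finiteness, there is a finite cover of injectivity radius greater than $1$. By \cite{Bre}, it has a geodesic triangulation $X$ whose tetrahedra are bilipschitz to a fixed one, with a universal constant. So $\wt X$ has bounded degree and is bilipschitz to $\mathbb H^3$, again with universal constants. A loop of length $\ell$ in $\wt X$ is then homotopically trivial in a subcomplex whose size is bounded in terms of $\ell$. There are finitely many such pairs of a complex and a loop. So the area is bounded by a universal function of $\ell$, and Lemma~\ref{l:std}(2) applies.
\end{proof}

\subsection{Translation lengths in high dimensions}

Theorem C fails in every dimension $n\ge5$. By the hyperbolic reflection trick of \cite{AOS}, each group $G_k$ of Subsection~\ref{s:four} embeds in the hyperbolic fundamental group of a closed aspherical PL $n$--manifold. By Theorem A, all these manifolds have $\rho_0$--filled triangulations. The argument of Subsection~\ref{s:four} shows that the translation length of $t$ tends to zero.

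\subsection{What remains open}

Our results concern the general scheme of small fillings, and the constant $\rho_0$ that we obtain is very large. Two questions on $8$--location itself are not settled here. The first, which underlies the question in \cite[Subsection 5.2]{Osa}, is whether some closed $4$--manifold has an $8$--located locally $5$--large triangulation. Theorem B shows only that some aspherical $4$--manifolds with hyperbolic fundamental group have none. The second is whether Proposition~\ref{p:virt} holds with $8$--location, or with Thurston's condition, in place of the $\rho$--filled condition.

\begin{thebibliography}{EMM}

\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, EMS Series of Lectures in Mathematics, 2015.

\bibitem[AOS]{AOS} G. Avramidi, B. Okun and K. Schreve, \emph{Homology growth, hyperbolization, and fibering}, arXiv:2301.06112.

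\bibitem[BHK]{BHK} E. Babson, C. Hoffman and M. Kahle, \emph{The fundamental group of random 2-complexes}, J. Amer. Math. Soc. \textbf{24} (2011). Numbering as in arXiv:1010.6043.

\bibitem[Bau]{Bau} G. Baumslag, \emph{On generalised free products}, Math. Z. \textbf{78} (1962).

\bibitem[Bes]{Bes} M. Bestvina, \emph{$\R$-trees in topology, geometry, and group theory}, in: Handbook of geometric topology, North-Holland, 2002.

\bibitem[BF]{BF} M. Bestvina and M. Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. \textbf{35} (1992); addendum, ibid. \textbf{43} (1996).

\bibitem[BKK]{BKK} M. Bestvina, M. Kapovich and B. Kleiner, \emph{Van Kampen's embedding obstruction for discrete groups}, Invent. Math. \textbf{150} (2002).

\bibitem[Bow]{Bow} B. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012).

\bibitem[Bre]{Bre} W. Breslin, \emph{Thick triangulations of hyperbolic $n$-manifolds}, Pacific J. Math. \textbf{241} (2009).

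\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BFM]{BFM} J. Bryant, S. Ferry and W. Mio, \emph{$UV^k$-mappings on homology manifolds}, Algebr. Geom. Topol. \textbf{13} (2013).

\bibitem[Dav]{Dav} M. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[EMM]{EMM} M. Elder, J. McCammond and J. Meier, \emph{Combinatorial conditions that imply word-hyperbolicity for 3-manifolds}, Topology \textbf{42} (2003).

\bibitem[J\'S]{JS} T. Januszkiewicz and J. \'Swi\c{a}tkowski, \emph{Simplicial nonpositive curvature}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{104} (2006).

\bibitem[KK]{KK} M. Kapovich and B. Kleiner, \emph{Coarse Alexander duality and duality groups}, J. Differential Geom. \textbf{69} (2005).

\bibitem[Laz]{Laz} I.-C. Laz\u{a}r, \emph{A combinatorial negative curvature condition implying Gromov hyperbolicity}, arXiv:1501.05487.

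\bibitem[Li]{Li} T. Li, \emph{Boundary curves of surfaces with the 4-plane property}, Geom. Topol. \textbf{6} (2002).

\bibitem[MS]{MS} J. Morgan and P. Shalen, \emph{Degenerations of hyperbolic structures, III: Actions of 3-manifold groups on trees and Thurston's compactness theorem}, Ann. of Math. \textbf{127} (1988).

\bibitem[Oll]{Oll} Y. Ollivier, \emph{A January 2005 invitation to random groups}, Ensaios Matem\'aticos \textbf{10}, 2005.

\bibitem[Osa]{Osa} D. Osajda, \emph{Combinatorial negative curvature and triangulations of three-manifolds}, arXiv:1312.5361.

\bibitem[Osi]{Osi} D. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. \textbf{179} (2006).

\bibitem[P\'S]{PS} P. Przytycki and J. \'Swi\c{a}tkowski, \emph{Flag-no-square triangulations and Gromov boundaries in dimension 3}, Groups Geom. Dyn. \textbf{3} (2009).

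\bibitem[RS]{RS} C. Rourke and B. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem[Thu]{Thu} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1978--1980.

\bibitem[Vol]{Vol} A. Volovikov, \emph{On the van Kampen--Flores theorem}, Math. Notes \textbf{59} (1996).

\bibitem[Walk]{Walk} D. Walkup, \emph{The lower bound conjecture for 3- and 4-manifolds}, Acta Math. \textbf{125} (1970).

\bibitem[Wall]{Wall} C. T. C. Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. (2) \textbf{3} (1971).

\end{thebibliography}

\end{document}
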